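\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,slashed,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\dirac}{\slashed{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Area-minimising currents in $\R^4$]{The Fueter-Dirac Operator and the Bernstein Problem for Area-Minimising Currents in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every entire area-minimising integral $2$--current in $\R^4$ is the zero divisor of an entire function, for a suitable orthogonal complex structure. Nothing is assumed about area growth, conformal type, singularities or connectedness. This removes the hypothesis of quadratic area growth from the classification of minimisers by Edelen, Franco Reyna and Minter. The main tool is a Weitzenb\"ock formula relating the second variation of area to the Fueter-Dirac operator of the surface. Branch points are removed by perturbing Plateau problems, and different components are compared by moving them in holomorphic pencils.
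\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Calibrated geometry is the main source of submanifolds which minimise volume on every compact set. Its oldest instance is Wirtinger's inequality, by which the zero divisor of an entire function on $\C^2$ is area-minimising in $\R^4$ \cite{Fed}. The Bernstein problem for $2$--currents in $\R^4$ asks whether these are the only entire minimisers; it is the first case of higher codimension in \cite[Question 1]{EFM2}. In this article, we show that they are.

Morgan \cite{Mor} settled the case of cones. Micallef \cite{Mic1,Mic2} then proved that a complete oriented stable minimal surface in $\R^4$, possibly branched, is holomorphic if it is parabolic. More recently, Edelen, Franco Reyna and Minter \cite{EFM1} showed that entire minimisers in $\R^4$ with quadratic area growth are algebraic, and Colding and Minicozzi \cite{CM} deduced quadratic growth from a sublinear bound on the height. For stable surfaces in higher codimension, under restrictions on the genus or the conformal type, see \cite{FS,CKM,ST,LW}. A divisor, however, may grow arbitrarily fast and have infinitely many components and cusps, and its components need not be parabolic. Our result (Theorem \ref{main}) covers all cases:
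\begin{quote}
\emph{an integral $2$--current without boundary in $\R^4$ is area-minimising if, and only if, it is the zero divisor of an entire function for some orthogonal complex structure.}
\end{quote}
Stability alone cannot give this conclusion, for two reasons:
\begin{enumerate}[(i)]
\item \emph{branch points}: there are complete, stable, non-flat branched minimal surfaces in $\R^3$ \cite{Mic2}, and these are not holomorphic in $\R^4$;
\item \emph{components}: a union of curves which are holomorphic for different complex structures is stable. If they are disjoint and grow fast, there is neither an intersection point nor a tangent cone at infinity at which to compare them.
\end{enumerate}

Our starting point is the method of Moreno and S\'a Earp \cite{MSE} for associative submanifolds. They write normal vectors as products of spinors, using $\R^4\otimes\C\cong S^+\otimes S^-$, and derive a vanishing theorem from a Weitzenb\"ock formula for the Fueter-Dirac operator. Section \ref{sec1} introduces the corresponding operator $\dirac$ on a minimal surface $F:\Sigma\to\R^4=\HH$ and recalls the facts about currents that we use.

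In Section \ref{sec2}, we prove that the second variation $Q$ satisfies
\begin{equation}\label{intro}
\sum_{q\in\{1,\mathbf i,\mathbf j,\mathbf k\}}Q\big(\Phi\,q\,(F-p)\big)=2\int_\Sigma|F-p|^2\,|\dirac\Phi|^2
\end{equation}
for every $p\in\HH$ and every compactly supported spinor $\Phi$. The zero of the weight at $p$ leads to a vanishing theorem for limits of stable immersions, which needs no area bound (Theorem \ref{vanishing}). Tracing the second variation over a family of fields is a classical device \cite{LS}. The closest relative of \eqref{intro} that we know is an identity of Carlotto, Li and Wang \cite{CLW} for closed minimal surfaces in $S^4$; spinors were applied to stable surfaces in $\R^3$ by Stryker \cite{Str}.

Section \ref{sec3} deals with (i) and (ii). We show that solutions of the Plateau problem for almost every boundary on a sphere have no branch points (Proposition \ref{generic}), so that the vanishing theorem applies to each component of an entire minimiser. Finally, we embed any irreducible curve of $\C^2$ in a pencil along which it can be moved at an arbitrarily small cost in area (Proposition \ref{moving}). Two components can then be made to cross, and this forces their complex structures to agree.

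\section{Quaternions, minimising currents and the Fueter-Dirac operator}\label{sec1}

\subsection{Oriented planes in four dimensions}

Identify $\R^4$ with $\HH$, with $\langle a,b\rangle=\real(\bar ab)$. Both half-spin representations are copies of $\HH$, and the product of quaternions realises a vector as a product of spinors. We write $\sum_q$ for the sum over $q\in\{1,\mathbf i,\mathbf j,\mathbf k\}$. For this, or any other, orthonormal basis,
\begin{equation}\label{traces}
\sum_q\langle a,xq\rangle\langle b,yq\rangle=\langle\bar ax,\bar by\rangle,
\qquad \sum_q\bar qxq=4\real x .
\end{equation}
If $a\perp b$, then $\bar ab=-\bar ba$ and $a\bar b=-b\bar a$.

An oriented plane $P$ with oriented orthonormal basis $e_1,e_2$ defines the unit imaginary quaternions
$$
\nu^+(P)=e_2\bar e_1,\qquad \nu^-(P)=\bar e_1e_2 .
$$
One has $\nu^+x=x\nu^-$ on $P$ and $\nu^+x=-x\nu^-$ on $P^\perp$, so the pair $(\nu^+,\nu^-)$ determines $P$. Left multiplication by $\nu^+$ rotates each of $P$ and $P^\perp$ through a right angle. The orthogonal complex structures of $\HH$ are the left and the right multiplications by unit imaginary quaternions $u$, and conjugation exchanges the two families. The plane $P$ is complex, with its complex orientation, exactly when $\nu^+(P)=u$ in the first case and $\nu^-(P)=u$ in the second.

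\begin{lemma}\label{foliation}
Let $P$ be the field of tangent planes to the level curves of a submersion from an open subset of $\HH$ to $\C$, holomorphic for left multiplication by $u$. Then $\nu^-=\nu^-(P)$ satisfies $d\nu^-(uX)=\nu^-\,d\nu^-(X)$ for all $X\in\HH$.
\end{lemma}

\begin{proof}
Locally $P$ is spanned by $e$ and $ue$, where $e$ is a nowhere zero holomorphic vector field, so $de(uX)=u\,de(X)$. Put $\theta=e^{-1}de$. Then $\nu^-=e^{-1}ue$, whence $d\nu^-=\nu^-\theta-\theta\nu^-$ and $\theta(uX)=\nu^-\theta(X)$.
\end{proof}

\subsection{Minimal surfaces and their Dirac operator}

Let $F:\Sigma\to\HH$ be a minimal immersion of an oriented surface, with normal bundle $N$. Let $e_1,e_2$ be a local oriented orthonormal frame, viewed in $\HH$, and $\partial_i$ the derivative along $e_i$. The second fundamental form $A_{ij}$ defines an endomorphism of $N$,
$$
\cA V=\sum_{i,j}\langle A_{ij},V\rangle A_{ij}.
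$$
Its trace-free part $\cA_0$ is invertible wherever it is nonzero, since $N$ has rank two. Differentiating $e_2=\nu^+e_1=e_1\nu^-$ in a frame which is parallel at the given point, we find
\begin{equation}\label{dnu}
(\partial_i\nu^+)e_1=A_{i2}-\nu^+A_{i1},\qquad e_1\,\partial_i\nu^-=A_{i2}+\nu^+A_{i1}.
\end{equation}

\begin{lemma}\label{circular}
If $\Sigma$ is connected and $\cA_0=0$ on a nonempty open set, then $F$ is holomorphic for some orthogonal complex structure.
\end{lemma}

\begin{proof}
As $A_{22}=-A_{11}$, the condition $\cA_0=0$ says that $A_{11}$ and $A_{12}$ are orthogonal and of equal length, that is, $A_{12}=\pm\nu^+A_{11}$. By \eqref{dnu}, $d\nu^+=0$ or $d\nu^-=0$ at each such point. Both maps are real analytic, so one of them is constant.
\end{proof}

\begin{definition}
The \emph{Fueter-Dirac operator} of $F$ acts on functions $\Phi:\Sigma\to\HH$ by
$$
\dirac\Phi=\bar e_1\,\partial_1\Phi+\bar e_2\,\partial_2\Phi .
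$$
\end{definition}

This operator is elliptic. Since $\Delta F=0$, its formal adjoint is $\dirac^*=-\sum_ie_i\partial_i$, which is, up to sign, the Fueter-Dirac operator of the congruent immersion $\bar F$.

\begin{lemma}\label{rotation}
$\dirac(\nu^+\Phi)=\nu^-\dirac\Phi$.
\end{lemma}

\begin{proof}
By \eqref{dnu} and minimality, $\partial_2\nu^+=-\nu^+\partial_1\nu^+$. Hence $\dirac\nu^+=(\bar e_1-\bar e_2\nu^+)\partial_1\nu^+=0$. Moreover $\bar e_i\nu^+=\nu^-\bar e_i$.
\end{proof}

\subsection{Area-minimising currents}

Currents are locally integral and two-dimensional, and $\|T\|$ is the mass measure of $T$; see \cite{Sim}. We call $T$ \emph{minimising} if $\|T\|(B)\le\|T+X\|(B)$ for every open ball $B$ and every integral cycle $X$ with compact support in $B$. We call it \emph{entire} if $\partial T=0$. We use four known results.

\begin{enumerate}[(R1)]
\item (Chang \cite{Cha}; De Lellis, Spadaro and Spolaor \cite{DSS}.) Away from its boundary, a minimising current is a classical branched minimal surface with a discrete singular set. In the entire case, $T=\sum n_kS_k$ with integers $n_k\geq1$ and $S_k=F_{k\#}[\Sigma_k]$. Here the $\Sigma_k$ are connected Riemann surfaces, and $\bigsqcup F_k$ is a proper conformal harmonic map which is an embedding outside a discrete set. We call the $S_k$ the \emph{components} of $T$.
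\item (Allard \cite{All}.) If the boundary of a compactly supported minimising current is a smooth embedded closed $1$--manifold of multiplicity one in a round sphere, then near its boundary the current is a smooth embedded surface with boundary, of multiplicity one.
\item (\cite[\S24 and \S34]{Sim}.) A limit of minimising currents with locally bounded mass, and without boundary in an open set, is minimising there, and the mass measures converge. The convergence is smooth near the regular points of multiplicity one of the limit.
\item (Morgan \cite{Mor}.) If $P\neq-P'$ are oriented planes through the origin and $P+P'$ is minimising, then both are complex for one orthogonal complex structure.
\end{enumerate}

\begin{definition}
Two entire currents form a \emph{minimising pair} if, for all $B$ and $X$ as above,
$$
\|T\|(B)+\|T'\|(B)\le\|T+T'+X\|(B).
$$
\end{definition}

In (R1) we have $\|T\|=\sum n_k\|S_k\|$. By the triangle inequality, each component is minimising, and any two distinct components form a minimising pair.

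\begin{lemma}\label{planes}
Let $(T,T')$ be a minimising pair. Suppose that $T$ and $T'$ are smooth of multiplicity one near a common point, with tangent planes $P$ and $P'$, or else that they are affine planes parallel to $P$ and $P'$. Then
\begin{equation}\label{share}
\nu^+(P)=\nu^+(P')\quad\text{or}\quad\nu^-(P)=\nu^-(P').
\end{equation}
\end{lemma}

\begin{proof}
Blow up $T+T'$ at the common point in the first case, and blow it down in the second. By (R3), the limit $P+P'$ is minimising and has mass $2\pi$ in the unit ball. So $P\ne-P'$, and (R4) applies.
\end{proof}

\section{The Weitzenb\"ock formula for the second variation}\label{sec2}

\subsection{Variations given by products of spinors}

For pairs $Y=(Y_1,Y_2)$ and $U=(U_1,U_2)$ of quaternions, set
$$
b(Y,U)=\sum_i\langle Y_i^\perp,U_i^\perp\rangle+\sum_{i,j}\Big(\langle e_i,Y_i\rangle\langle e_j,U_j\rangle-\langle e_i,Y_j\rangle\langle e_j,U_i\rangle\Big).
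$$
For $X\in C_c^\infty(\Sigma,\HH)$, write $dX=(\partial_1X,\partial_2X)$. The second variation of area along $F+tX$ is (cf. \cite[\S9]{Sim})
\begin{equation}\label{second}
Q(X)=\int_\Sigma b(dX,dX)=\int_\Sigma|\nabla^\perp X^\perp|^2-\langle\cA X^\perp,X^\perp\rangle .
\end{equation}
The immersion is \emph{stable} if $Q\geq0$. We also write $Q$ for the associated bilinear form.

\begin{lemma}\label{algebra}
For $Y\in\HH^2$ and $x\in\HH$:
\begin{enumerate}[\rm(i)]
\item $\sum_qb(Yq,Yq)=2|\bar e_1Y_1+\bar e_2Y_2|^2$;
\item if $U=(xe_1,xe_2)$, then $b(Y,U)=\sum_i\langle Y_i,U_i\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $D=\bar e_1Y_1+\bar e_2Y_2$. By \eqref{traces}, and because $N$ has rank two,
$$
\sum_qb(Yq,Yq)=2|Y|^2+|D|^2-\big(|Y|^2+2\langle\bar e_1Y_2,\bar e_2Y_1\rangle\big).
$$
From $e_2\bar e_1=-e_1\bar e_2$ we get $2\langle\bar e_1Y_2,\bar e_2Y_1\rangle=-2\langle\bar e_2Y_2,\bar e_1Y_1\rangle=|Y|^2-|D|^2$.

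(ii) Multiplication by an imaginary quaternion is skew, so
$$
\langle e_j,U_i\rangle+\langle e_i,U_j\rangle=2\delta_{ij}\real x=\delta_{ij}\sum_k\langle e_k,U_k\rangle .
$$
The second sum in $b(Y,U)$ is therefore $\sum_{i,j}\langle e_i,Y_j\rangle\langle e_i,U_j\rangle$.
\end{proof}

\begin{theorem}\label{weitzenbock}
Let $G\equiv1$, or let $G=F-p$ with $p\in\HH$. For every $\Phi\in C_c^\infty(\Sigma,\HH)$,
$$
\sum_qQ(\Phi qG)=2\int_\Sigma|G|^2|\dirac\Phi|^2 .
$$
\end{theor em}

\begin{proof}
For $G\equiv1$ this is Lemma \ref{algebra}(i). For $G=F-p$, the field $X_q=\Phi qG$ has $\partial_iX_q=(\partial_i\Phi)qG+\Phi qe_i$. The four quaternions $qG$ are orthogonal and of length $|G|$. Lemma \ref{algebra} and \eqref{traces} give
\begin{align*}
\sum_qb(dX_q,dX_q)&=2|G|^2|\dirac\Phi|^2+2\sum_{q,i}\langle(\partial_i\Phi)qG,\Phi qe_i\rangle+8|\Phi|^2\\
&=2|G|^2|\dirac\Phi|^2+8\sum_i\langle\Phi,\partial_i\Phi\rangle\langle e_i,G\rangle+8|\Phi|^2 .
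\end{align*}
By minimality $\dv G^\top=2$, so the last two terms add up to $4\dv(|\Phi|^2G^\top)$.
\end{proof}

\subsection{The vanishing theorem}

We first compare a normal field with its rotation through a right angle, an idea of Micallef \cite{Mic1}.

\begin{lemma}\label{coercive}
Let $F$ be stable, let $G$ be as in Theorem \ref{weitzenbock}, and let $D\subset\Sigma$ be a closed disc on which $\cA_0\ne0$. For all $\Phi\in C_c^\infty(\Sigma,\HH)$ and all smooth $\Theta:\Sigma\to\HH$ supported in $D$,
\begin{align}
\Big|\int|G|^2\langle\Phi,\Theta\rangle\Big|&\le K\|\Theta\|_{C^1}\,\big\||G|\dirac\Phi\big\|_{L^2(\Sigma)},\label{est1}\\
\Big|\int\langle\Phi,\Theta\rangle\Big|&\le K\|\Theta\|_{C^1}\,\|\dirac^*\Phi\|_{L^2(\Sigma)}.\label{est2}
\end{align}
The constant $K$ depends only on $F|_D$ and $G|_D$, and it is uniform under small smooth perturbations of these.
\end{lemma}

\begin{proof}
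Let $E=\int|G|^2|\dirac\Phi|^2$ and $V_q=(\Phi qG)^\perp$, so that $\nu^+V_q=(\nu^+\Phi qG)^\perp$. Apply Theorem \ref{weitzenbock} to $\Phi$ and to $\nu^+\Phi$. By stability and Lemma \ref{rotation}, both $Q(V_q)$ and $Q(\nu^+V_q)$ are at most $2E$. The rotation $\nu^+$ of $N$ is parallel, so \eqref{second} gives
$$
Q(\nu^+V_q,\nu^+W)-Q(V_q,W)=2\int\langle V_q,\cA_0W\rangle
$$
for every normal field $W$ supported in $D$. By the Cauchy--Schwarz inequality for $Q$, the left side is bounded by a constant times $\|W\|_{C^1}\sqrt E$. Take $W=\cA_0^{-1}(\Theta qG)^\perp$ and sum over $q$. By \eqref{traces}, $\sum_q\langle V_q,(\Theta qG)^\perp\rangle=2|G|^2\langle\Phi,\Theta\rangle$, and \eqref{est1} follows. Applied to $\bar F$ with $G\equiv1$, it gives \eqref{est2}.
\end{proof}

\begin{theorem}\label{vanishing}
Let $F_j:\Sigma_j\to B_{R_j}(0)$ be proper stable minimal immersions of oriented surfaces, with $R_j\to\infty$. Suppose that a closed disc $D$ is embedded in every $\Sigma_j$, and that $F_j|_D$ converges smoothly to an embedding $F_\infty$. Then $\cA_0\equiv0$ for $F_\infty$.
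\end{theorem}

\begin{proof}
Otherwise, shrink $D$ so that $\cA_0\ne0$ on $D$ for $F_\infty$, hence for $F_j$ with $j$ large. Below, $K$ denotes constants independent of $j$. Fix an interior point $y\in D$ and a smooth real function $\eta$, supported in $D$ and equal to $1$ near $y$. Set $G_j=F_j-F_j(y)$.

The functions $|G_j|$ are uniformly positive on the support of $d\eta$. So we may take $\Theta=|G_j|^{-2}\dirac^*\eta$ in \eqref{est1}:
$$
\Big|\int\langle\Phi,\dirac^*\eta\rangle\Big|\le K\big\||G_j|\dirac\Phi\big\|_{L^2},\qquad\Phi\in C_c^\infty(\Sigma_j,\HH).
$$
The Hahn--Banach theorem provides $Y_j$, with $\|Y_j\|_{L^2}\le K$, such that
$$
\int\langle\Phi,\dirac^*\eta\rangle=\int\langle|G_j|\dirac\Phi,Y_j\rangle
$$
for all these $\Phi$. Thus $\Xi_j=\eta-|G_j|Y_j$ solves $\dirac^*\Xi_j=0$ weakly, and it is smooth by ellipticity. Since $(\eta-\Xi_j)/|G_j|$ is square integrable near $y$ and $1/|G_j|$ is not, we have
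\begin{equation}\label{xi}
\Xi_j(y)=1,\qquad\int_{\Sigma_j}\frac{|\Xi_j|^2}{1+|G_j|^2}\le K .
\end{equation}

Fix a smooth $\vartheta:\R\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and let
$$
\chi_j=\vartheta\big(2\log(1+|G_j|^2)/\log R_j\big).
$$
For large $j$ this function has compact support, by properness, and equals $1$ on $D$. By \eqref{xi},
$$
\|\dirac^*(\chi_j\Xi_j)\|_{L^2}^2=\int|\nabla\chi_j|^2|\Xi_j|^2\le K(\log R_j)^{-2}.
$$
Hence, by \eqref{est2}, $\Xi_j\to0$ weakly in the interior of $D$. But the $\Xi_j$ are bounded in $L^2(D)$ and solve elliptic systems whose coefficients converge smoothly. So the convergence is locally uniform, which contradicts $\Xi_j(y)=1$.
\end{proof}

\section{The area-minimising case and the Bernstein problem}\label{sec3}

\subsection{Branch points and generic boundaries}

Branch points are known to be non-generic for minimal discs in $\R^n$, $n\geq4$ \cite{BT}, and for minimising cycles under perturbation of the metric \cite{Whi}. We need a statement for the flat metric and arbitrary topology, and we prove it by a dimension count of the same kind.

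Let $B\subset\R^4$ be a ball and $\Gamma\subset\partial B$ a smooth, closed, oriented, embedded $1$--manifold. Identify a tubular neighbourhood of $\Gamma$ in $\partial B$ with $\Gamma\times\R^2$. Choose linearly independent $\xi_1,\xi_2,\dots\in C^\infty(\Gamma,\R^2)$, with dense span and $\|\xi_k\|_{C^k}\le2^{-k}$. Give $I^\infty=[-1,1]^{\mathbb N}$ the product topology and the product of the uniform probability measures. For $s\in I^\infty$, let $\Gamma_s$ be the graph of $\xi(s)=\sum s_k\xi_k$.

Fix a compact surface $\Sigma$ without closed components, interior points $p_1,\dots,p_\ell$ with $\ell\ge1$, and integers $m_\alpha\ge2$. Let $\cZ$ be the set of triples $(s,\mathfrak j,F)$, where $\mathfrak j$ is a smooth complex structure on $\Sigma$ and $F:\Sigma\to\bar B$ is a smooth conformal harmonic map such that:
\begin{enumerate}[(i)]
\item $F$ maps $\partial\Sigma$ diffeomorphically onto $\Gamma_s$;
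\item $dF$ vanishes only at the points $p_\alpha$, and there to order exactly $m_\alpha-1$.
\end{enumerate}
With the $C^\infty$ topology on $(\mathfrak j,F)$, this is a Borel subset of a Polish space. We work near a base point $(s^0,\mathfrak j^0,F^0)\in\cZ$.

The normal bundle $N$ of $F^0$ extends smoothly over the $p_\alpha$, because the holomorphic map $[\partial F^0]$ does. The second expression in \eqref{second} is conformally invariant. So, in a smooth conformal metric on $\Sigma$, it defines a Jacobi operator $\cJ$ of Laplace type with smooth coefficients. The Hopf lemma, applied to $|F^0|^2$ with the origin at the centre of $B$, shows that $F^0$ is transverse to $\partial B$. This identifies $N|_{\partial\Sigma}$ with the trivial bundle $\Gamma\times\R^2$.

\begin{lemma}\label{count}
Let $E_n$ be the span of $\xi_1,\dots,\xi_n$. Let $\cV_n$ be the space of pairs $(V,a)$, with $V$ a smooth section of $N$ and $a\in(\R^4)^\ell$, such that $\cJ V=0$, $V|_{\partial\Sigma}\in E_n$, and the $1$--jet of $V-a_\alpha^\perp$ vanishes at $p_\alpha$ for every $\alpha$. Then $\dim\cV_n=n-2\ell$ for large $n$.
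\end{lemma}

\begin{proof}
The operator
\begin{gather*}
\mathcal P:H^3(\Sigma,N)\oplus\R^{4\ell}\to H^1(\Sigma,N)\oplus H^{5/2}(\partial\Sigma,N)\oplus\R^{6\ell},\\
\mathcal P(V,a)=\big(\cJ V,\ V|_{\partial\Sigma},\ (j^1_{p_\alpha}(V-a_\alpha^\perp))_\alpha\big),
\end{gather*}
is Fredholm of index $-2\ell$, since the Dirichlet problem has index zero. It suffices to show that its image and $E_n$ span the target for large $n$. The image is closed and of finite codimension, so we need only show that a functional $(W,\zeta,\lambda)$ which annihilates it and every $E_n$ is zero.

By density, $\zeta=0$. Add a collar to $\Sigma$ and extend $N$ and $\cJ$ over it. Then $W$ is a distribution supported in $\Sigma$, and $\cJ^*W=-\lambda\circ j^1$ is a distribution of order at most one supported at the $p_\alpha$. Every component of $\Sigma$ meets the collar. By elliptic regularity and unique continuation, $W$ is therefore supported at the $p_\alpha$. If $W$ were nonzero, $\cJ^*W$ would have order at least two. Hence $W=0$ and $\lambda=0$.
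\end{proof}

Fix such an $n$. We describe the surfaces close to $F^0$ in two overlapping ways.

Near $p_\alpha$, write $m=m_\alpha$, let $v\in\C^4$ be the leading coefficient of $\partial F^0$, and let a dot denote the complex bilinear product. For a triple near the base point, the primitive of $\bar v\cdot\partial F$ which vanishes at $p_\alpha$ has a zero of order exactly $m$. It is thus $z^m$, for a holomorphic coordinate $z$. In this coordinate, on a fixed disc $|z|\le5r$, the map $F$ becomes
\begin{equation}\label{normalform}
F_\alpha=c_\alpha+2\real f_\alpha,\qquad f_\alpha=O(z^m),\quad f_\alpha'\cdot f_\alpha'=0,\quad\bar v\cdot f_\alpha=z^m,
\end{equation}
with $c_\alpha\in\R^4$ and $f_\alpha$ holomorphic. Isothermal coordinates can be chosen to depend continuously on $\mathfrak j$. So, for a continuous choice of the root $z$, we have $F_\alpha\to F^0_\alpha$ smoothly as the triple tends to the base point.

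Using the coordinates $z$ of the base point, let $\Sigma_t$ be the complement of the discs $|z|<tr$. Over $\Sigma_{1/2}$, choose an immersed tubular neighbourhood of $F^0$, modelled on $N$, which over $\partial\Sigma$ is given by $(x,w)\mapsto(x,\xi(s^0)(x)+w)\in\Gamma\times\R^2$. A nearby surface is then the graph of a small section $u$, with $u|_{\partial\Sigma}=\xi(s)-\xi(s^0)$. This section solves a quasilinear elliptic system whose linearisation at $0$ is the Jacobi equation.

By unique continuation, $\cV_n$ injects into $C^0(\Sigma_1,N)\oplus\R^{4\ell}$. Choose a bounded linear map $\Lambda$ from this space to $\R^{n-2\ell}$ which is injective on $\cV_n$.

\begin{lemma}\label{lipschitz}
There are a neighbourhood $\mathcal U\subset\cZ$ of the base point and a constant $K$ such that
$$
|s-\tilde s|\le K\,|\Lambda(u-\tilde u,c-\tilde c)|
$$
for any two elements of $\mathcal U$ with $s_k=\tilde s_k$ for all $k>n$.
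\end{lemma}

\begin{proof}
Otherwise there is a sequence of such pairs, tending to the base point, with $s\ne\tilde s$ and $|\Lambda(u-\tilde u,c-\tilde c)|=o(|s-\tilde s|)$. Set
$$
\delta=\sup_{\Sigma_1}|u-\tilde u|+\sum_\alpha\sup_{|z|\le2r}|F_\alpha-\tilde F_\alpha| .
$$
The boundary values show that $|s-\tilde s|=O(\delta)$.

We first extend these bounds to larger sets. Regard the coordinates $z$ and $\tilde z$ of the two surfaces as functions on the base of the graphs. By the implicit function theorem, $u-\tilde u$ and $z-\tilde z$ are $O(\delta)$ over the annuli with radii $r/2$ and $r$. Now $u-\tilde u$ solves a linear elliptic system with smoothly convergent coefficients, and its boundary values lie in the finite-dimensional space $E_n$. Schauder estimates show that it is $O(\delta)$ in every $C^k(\Sigma_1)$. Next, the form $d(z^m)=\bar v\cdot\partial F$ is a smooth function of the $1$--jet of $u$. Integrating it outwards, we get $z-\tilde z=O(\delta)$ up to radius $4r$. Hence $F_\alpha-\tilde F_\alpha=O(\delta)$ on $|z|=3r$, and so on $|z|\le3r$ by the maximum principle.

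Along a subsequence, therefore, $(u-\tilde u)/\delta\to V$ smoothly on $\Sigma_1$, and $(F_\alpha-\tilde F_\alpha)/\delta\to H_\alpha$ smoothly on $|z|\le2r$. By the choice of $\delta$, these limits are not all zero. By \eqref{normalform}, $H_\alpha=a_\alpha+2\real\phi_\alpha$, where $\phi_\alpha$ is holomorphic and
\begin{equation}\label{linearised}
\phi_\alpha=O(z^m),\qquad\phi_\alpha'\cdot(f^0_\alpha)'=0,\qquad\bar v\cdot\phi_\alpha=0 .
\end{equation}
Both $V$ and $H_\alpha^\perp$ arise from difference quotients of minimal surfaces. They solve the Jacobi equation and agree on the overlaps, so they define a smooth Jacobi field $V$ on $\Sigma$. As $m\ge2$, we have $(V,a)\in\cV_n$. But $\Lambda(V,a)=0$, so $V=0$ and $a=0$.

It remains to see that $H_\alpha=0$, which will be a contradiction. Drop the index $\alpha$ and write $f=f^0_\alpha$. Since $H$ is tangential, $H=2\real(\beta f')$ for a complex function $\beta$ on the punctured disc. The second equation of \eqref{linearised} reads $|f'|^2\partial_z\bar\beta=0$, so $\beta$ is holomorphic. Hence $\beta f'=\phi+\sqrt{-1}\,\kappa$ for a constant $\kappa\in\R^4$. The left side is a null vector, so letting $z\to0$ gives $\kappa=0$. The last equation of \eqref{linearised} now gives $\beta=0$.
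\end{proof}

\begin{prop}\label{generic}
For almost every $s\in I^\infty$, no compactly supported minimising current with boundary $\Gamma_s$ has a branch point.
\end{prop}

\begin{proof}
Such a current lies in $\bar B$. By (R1) and (R2), it is parametrised by a compact branched minimal surface, which has no closed components and has multiplicity one. If there is a branch point, the current therefore arises from an element of $\cZ$, for one of countably many choices of $(\Sigma,p_\alpha,m_\alpha)$. Each $\cZ$ is covered by countably many open sets $\mathcal U$ as in Lemma \ref{lipschitz}.

The projection of $\mathcal U$ to $I^\infty$ is an analytic set, hence measurable. When the $s_k$ with $k>n$ are fixed, its slice in $[-1,1]^n$ is a Lipschitz image of a subset of $\R^{n-2\ell}$, and so is null. The claim follows from Fubini's theorem.
\end{proof}

\begin{theorem}\label{component}
Each component of an entire minimising current in $\R^4$ is an irreducible complex curve for some orthogonal complex structure.
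\end{theorem}

\begin{proof}
Let $S$ be a component and $D$ a closed disc in its regular part. For almost every large $R$, the sphere $\partial B_R$ misses the singular set of $S$ and is transverse to $S$. Let $S_R$ be the restriction of $S$ to $B_R$, and let $\Gamma=\partial S_R$.

We claim that $S_R$ is the only solution of the Plateau problem for $\Gamma$. If $S'$ is any solution, then $\tilde S=S-S_R+S'$ is an entire minimising current. Each of its components is unbounded, so it shares an open piece with $S$. By analytic continuation, it lies in the support of $S$. The regular part of $S$ is connected, so $\tilde S=S$ by the constancy theorem.

Every neighbourhood of $0$ in $I^\infty$ has positive measure. By Proposition \ref{generic}, there are $s^j\to0$ and solutions $M_j$ of the Plateau problem for $\Gamma_{s^j}$ without branch points. The interior of $M_j$ is given by a proper minimal immersion into $B_R$. This immersion is stable, since its area equals the mass of $M_j$. As $\Gamma_{s^j}-\Gamma$ bounds a current of mass tending to zero, every limit of the $M_j$ solves the Plateau problem for $\Gamma$. Hence $M_j\to S_R$, and the convergence is smooth along $D$ by (R3).

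Let $R\to\infty$ and take a diagonal sequence. Theorem \ref{vanishing} gives $\cA_0=0$ on $D$. By Lemma \ref{circular}, the parametrisation of $S$ is holomorphic. It is proper and has connected domain, so its image is an irreducible complex curve.
\end{proof}

\subsection{Moving a curve in a pencil}

We use the Ohsawa--Takegoshi theorem \cite{OT} in the following form. There is an absolute constant $K_0$ with this property. Let $L=\{z_2=0\}\subset\C^2$, let $\varphi$ be plurisubharmonic on a ball $B$, and let $0<\varepsilon\le1$. Then every holomorphic function $k_0$ on $B\cap L$, for which the right side below is finite, has a holomorphic extension $k$ to $B$ with
\begin{equation}\label{OT}
\int_B\frac{|k|^2e^{-\varphi}}{(1+|z_2|^2)^{1+\varepsilon}}\le\frac{K_0}{\varepsilon^2}\int_{B\cap L}|k_0|^2e^{-\varphi}.
\end{equation}
The dependence on $\varepsilon$ follows from \cite[Theorem 13.6]{Dem}, applied with $\alpha=1/\varepsilon$, the weight $\varphi+(1+\varepsilon)\log(1+|z_2|^2)$, and the section $z_2$ with squared norm $e^{-2\alpha}|z_2|^2/(1+|z_2|^2)$.

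Recall also that every effective divisor on $\C^2$ is the zero divisor of an entire function.

\begin{lemma}\label{pencil}
Let $C\subset\C^2$ be an irreducible curve, the divisor of an entire function $h$. There is an entire function $k$, not identically zero on $C$, such that $g=k/h$ satisfies, for every $t>0$,
\begin{equation}\label{growth}
\int_{\{|g|\ge t\}}\frac{|g|^{1/2}}{(1+|z|^2)^{1+\varepsilon}}\le\frac{K_t}{\varepsilon^2},\qquad0<\varepsilon\le\tfrac14 .
\end{equation}
\end{lemma}

\begin{proof}
The statement is invariant under translations and unitary maps. If $C$ is a line, say $\{z_1=0\}$, take $g=1/z_1$. Otherwise we may assume that $L$ passes through two distinct points $(w_1,0)$ and $(w_2,0)$ of $C$, and $L\not\subset C$ by irreducibility. The function $g_0=(z_1-w_1)^{-1}(z_1-w_2)^{-1}$ lies in $L^{3/2}(L)$, and $k_0=g_0\,h|_L$ is entire and not identically zero.

We first extend $k_0$ with an $L^{3/2}$ bound, following an argument of Berndtsson and P\u aun \cite{BP}. Put $\varphi=\frac34\log(|h|^2+1/R)$. By Montel's theorem, some holomorphic extension $k$ of $k_0$ to $B_R$ minimises
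$$
\mathcal I(k)=\int_{B_R}|k|^{3/2}e^{-\varphi}(1+|z_2|^2)^{-1-\varepsilon}.
$$
Apply \eqref{OT} with the weight $\varphi+\frac12\log|k|$, for which the right side is at most $M=K_0\varepsilon^{-2}\int_L|g_0|^{3/2}$. By H\"older's inequality, the resulting extension $\tilde k$ has $\mathcal I(\tilde k)\le M^{3/4}\mathcal I(k)^{1/4}$. Hence $\mathcal I(k)\le M$. Letting $R\to\infty$, we obtain from Montel's theorem and Fatou's lemma an entire extension $k_\varepsilon$ of $k_0$ with
\begin{equation}\label{Lp}
\int_{\C^2}|k_\varepsilon/h|^{3/2}(1+|z_2|^2)^{-1-\varepsilon}\le K\varepsilon^{-2}.
\end{equation}

We now remove the dependence on $\varepsilon$. We claim that there is a single entire $k\not\equiv0$ for which $g=k/h$ and $\mu=\min(|g|^{1/2},|g|^{3/2})$ satisfy
\begin{equation}\label{mu}
\int_{\C^2}\mu\,(1+|z|^2)^{-1-\varepsilon}\le K\varepsilon^{-2},\qquad0<\varepsilon\le\tfrac14 .
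\end{equation}
If the functions $k_\varepsilon$ with $\varepsilon\le\frac14$ all coincide, this follows from \eqref{Lp}. If two of them differ, their difference vanishes on $L$, and we write it as $z_2k$. Then
$$
\int_{\C^2}|z_2g|^{3/2}(1+|z_2|^2)^{-5/4}<\infty .
$$
On $|z_2|\ge1$, this implies that $|g|^{3/2}(1+|z|^2)^{-1}$ is integrable. On $|z_2|\le1$, Young's inequality gives $|g|^{1/2}\le|z_2g|^{3/2}+|z_2|^{-3/4}$, so that region contributes $O(1/\varepsilon)$ to \eqref{mu}. This proves the claim, and \eqref{growth} follows.

Finally, suppose that $k$ vanishes on $C$, so that $g$ is entire. By \eqref{mu}, the mean of $\mu$ over $B_R(x)$ tends to zero as $R\to\infty$, for each $x$. So does the mean of $|g|^{1/2}\le\mu+\mu^{1/3}$. As $|g|^{1/2}$ is subharmonic, $g\equiv0$, a contradiction.
\end{proof}

\begin{prop}\label{moving}
With the notation of Lemma \ref{pencil}, let $C_a$ be the divisor of $ah-k$. Almost every $a\in\C$ has the following property: whenever $(C,T')$ is a minimising pair, so is $(C_a,T')$.
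\end{prop}

\begin{proof}
Let $\tau=\log(e+|z|^2)$ and $\chi_j=\vartheta(j^{-1}\log\tau)$, with $\vartheta$ as in the proof of Theorem \ref{vanishing}. Then $|\nabla\chi_j|^2\le Kj^{-2}\tau^{-2}(1+|z|^2)^{-1}$. Taking $\varepsilon=1/\lambda$ in \eqref{growth}, we see that the integral of $|g|^{1/2}(1+|z|^2)^{-1}$ over $\{|g|\ge t,\ \tau\le\lambda\}$ is $O(\lambda^2)$. Summing over the shells $e^l\le\tau\le e^{l+1}$, with $j\le l<2j$, we get
\begin{equation}\label{cutoff}
\int_{\{|g|\ge t\}}|g|^{1/2}|\nabla\chi_j|^2\longrightarrow0\qquad\text{for every }t>0 .
\end{equation}
The singular points of $C$ and the zeros of $k$ on $C$ form a discrete set $\Pi$. By flattening the radial function $\chi_j$ near finitely many radii, we may assume that it is locally constant near $\Pi$. This preserves \eqref{cutoff}, because $|g|^{1/2}$ is locally integrable.

Let $a\ne0$ be a regular value of every function $\psi_j=\chi_j^4g$ on $\C^2\setminus C$. By Sard's theorem, almost every $a$ is one. The function $ah-\chi_j^4k$ is holomorphic near $\Pi$, and it is a submersion at its other zeros. Indeed, at a zero on $C\setminus\Pi$ we have $\chi_j=0$, and the differential is $a\,dh$. Its oriented zero set is thus an entire current $C_a^j$. This current equals $C_a$ on a ball whose radius tends to infinity with $j$, and it equals $C$ outside the support of $\chi_j$.

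Let $\omega$ be the K\"ahler form, and let $B'$ be a ball containing that support. Since $\omega$ is exact and calibrates $C$,
\begin{equation}\label{excess}
\|C_a^j\|(B')=\|C\|(B')+\mathcal E_j(a),\qquad\mathcal E_j(a)=\int\big(1-\omega(P)\big)\,d\|C_a^j\|,
\end{equation}
where $P$ is the oriented tangent plane. The integrand vanishes at the points of $C\setminus\Pi$. Off $C$, the current is a level set of $\psi=\psi_j$. The coarea factor $\mathbf J\psi$ satisfies
$$
\omega(P)\,\mathbf J\psi=\sum_i\big(|\psi_{z_i}|^2-|\psi_{\bar z_i}|^2\big),\qquad
\mathbf J\psi\le\tfrac12|d\psi|^2=\sum_i\big(|\psi_{z_i}|^2+|\psi_{\bar z_i}|^2\big).
$$
Since $g$ is holomorphic, it follows that, where $\chi_j>0$,
$$
(1-\omega(P))\,\mathbf J\psi\le2\sum_i|\psi_{\bar z_i}|^2=8|\psi|^2\chi_j^{-2}|\nabla\chi_j|^2 .
$$
Where $|\psi|\ge t$, we have $|g|\ge t$ and $\chi_j^{-2}\le(|g|/t)^{1/2}$. By the coarea formula and \eqref{cutoff},
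$$
\int_{\{t\le|a|\le1/t\}}\mathcal E_j(a)\,da\le8t^{-5/2}\int_{\{|g|\ge t\}}|g|^{1/2}|\nabla\chi_j|^2\longrightarrow0 .
$$
Fatou's lemma gives $\liminf_j\mathcal E_j(a)=0$ for almost every $a$.

Fix such an $a$. Let $(C,T')$ be a minimising pair and $X$ a cycle with compact support in a ball $B$. For large $j$ we have $C_a^j=C_a$ on $B$. Testing the pair with the cycle $C_a^j-C+X$, we find
\begin{align*}
\|C\|(B')+\|T'\|(B')&\le\|C_a^j+T'+X\|(B')\\
&\le\|C_a+T'+X\|(B)+\|C_a^j\|(B'\setminus B)+\|T'\|(B'\setminus B).
\end{align*}
By \eqref{excess}, this says that $\|C_a\|(B)+\|T'\|(B)\le\|C_a+T'+X\|(B)+\mathcal E_j(a)$. Now take the lower limit in $j$.
\end{proof}

\subsection{The classification of entire minimisers}

\begin{theorem}\label{main}
Let $T$ be an area-minimising locally integral $2$--current in $\R^4$ with $\partial T=0$. Then there are an orthogonal complex structure $J$ on $\R^4$ and an entire function on $(\R^4,J)$ whose zero divisor is $T$.
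\end{theorem}

\begin{proof}
It suffices to find one $J$ for which all the components of $T$ are complex curves with their complex orientations.

Suppose first that all the components are planes. By Lemma \ref{planes}, any two satisfy \eqref{share}. If all have the same $\nu^+$, we are done. Otherwise choose two with different $\nu^+$; they have the same $\nu^-$. Any other component differs in $\nu^+$ from one of these two, so it has that $\nu^-$ as well.

Suppose now that some component $C$ is not a plane. By Theorem \ref{component}, it is complex for some $J$. After a conjugation, we may assume that $J$ is left multiplication by $u$. Let $C'$ be another component, complex for $J'$. Let $g$ and $g'$ be the meromorphic functions which Lemma \ref{pencil} associates with $(C,J)$ and $(C',J')$. Applying Proposition \ref{moving} twice, we see that $(C_a,C'_{a'})$ is a minimising pair whenever $a$ and $a'$ lie outside a certain null subset of $\C$.

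Let $\Omega$ be the dense open set on which $g$ and $g'$ are finite and are submersions. Let $P$ and $P'$ be the fields of tangent planes to their level curves. Preimages of null sets under submersions are null. So Lemma \ref{planes} shows that \eqref{share} holds almost everywhere in $\Omega$, and hence everywhere, by continuity.

We claim that $\nu^+(P')=u$ throughout $\Omega$. If not, there is a ball in $\Omega$ on which $\nu^+(P')\ne u$, and there $\nu^-(P)=\nu^-(P')=:\nu^-$. If $J'$ is a right multiplication, then $\nu^-$ is constant. If $J'$ is left multiplication by $u'$, then $u'\ne u$, and Lemma \ref{foliation} gives
$$
d\nu^-\big((u-u')X\big)=0\qquad\text{for all }X\in\HH,
$$
so again $\nu^-$ is constant. In both cases $P$ is a constant complex line on the ball. By analytic continuation, $g$ is invariant under translations along this line, and so is its polar set $C$. Being irreducible, $C$ is then a plane, contrary to our assumption.

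Near a general point of $C'$, the function $1/g'$ is a submersion having $C'$ as a level curve. So $P'$ extends continuously there to the tangent plane of $C'$. Hence $\nu^+\equiv u$ on $C'$, and $C'$ is complex for $J$.
\end{proof}

\begin{corollary}
Every entire area-minimising $2$--current in $\R^4$ is calibrated by a constant K\"ahler form. In particular, it minimises among currents with real coefficients, and all its integer multiples are area-minimising.
\end{corollary}

\section*{Afterword}

The codimension enters through Lemma \ref{algebra}(i). The terms in $|Y|^2$ cancel there because the normal bundle has rank two, so the argument says nothing about surfaces in $\R^n$ for $n\ge5$. It is also qualitative, since the constant in Lemma \ref{coercive} degenerates as $\cA_0\to0$. We do not know whether an area-minimising surface in a ball of $\R^4$ satisfies a universal bound $\min(|d\nu^+|,|d\nu^-|)\le K/\rho$, where $\rho$ is the distance to the boundary. Such a bound would be a local form of Theorem \ref{component}.

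\end{document}
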